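\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,tikz-cd,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\ch}{\mathrm{ch}}
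\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Bil}{Bil}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Multiplicative motivic decompositions for Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maulik, Shen, and Yin conjectured that the decomposition theorem for a Hitchin system lifts to a grading of its relative Chow motive as an algebra. We prove the following. (a) The conjecture holds in rank two, over the whole Hitchin base. (b) It holds over the whole base for parabolic Hitchin systems with full flags and arbitrary residues, for $\mathrm{GL}_n$ and for every almost simple group, if the canonical bundle of the punctured curve is torsion. Without this hypothesis it holds modulo algebraic equivalence. (c) For the same groups, it holds for the usual Hitchin system Zariski locally on the elliptic locus.

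The gradings come from derivations of the relative motive. We construct them using a moving pole in rank two, and using global Springer theory and a vanishing theorem for cycles on the triple Steinberg variety in general.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

By the work of Beauville \cite{Be} and Deninger--Murre \cite{DM}, the motive of an abelian scheme is a graded algebra. Singular fibers usually destroy this structure: it fails for some families of compactified Jacobians of nodal curves, even in cohomology \cite{BMSY}. For Lagrangian fibrations, and in particular for Hitchin systems, it is expected to survive.

Maulik, Shen, and Yin \cite{MSY2} lifted the decomposition theorem for the $\mathrm{GL}_n$-Hitchin system to algebraic cycles, and left its compatibility with cup-product as a conjecture. In this paper we prove the conjecture in rank two, and we prove its analogue for a large class of Hitchin systems of every Lie type.

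\subsection{Multiplicative decompositions}

The ground field is $\BC$, and Chow groups and motives have rational coefficients. Let $f:M\to B$ be a proper morphism from a nonsingular variety or Deligne--Mumford stack to a nonsingular variety, and set $N=\dim M-\dim B$.

\begin{defn}
A \emph{motivic decomposition} for $f$ is a decomposition into orthogonal projectors
\[
[\Delta_{M/B}]=\Fr_0+\dots+\Fr_{2N}\in \Chow_*(M\times_BM)
\]
such that $\Fr_k$ acts on ${}^{\mathfrak p}\mathcal H^{l+\dim B}(Rf_*\BQ_M)$ as the identity for $l=k$ and as zero otherwise. It is \emph{multiplicative} if the small diagonal satisfies
\begin{equation}\label{mult}
\Fr_m\circ[\Delta^{\mathrm{sm}}_{M/B}]\circ(\Fr_k\times\Fr_l)=0\in\Chow_*(M\times_BM\times_BM),\qquad m\neq k+l.
\end{equation}
It is \emph{multiplicative modulo algebraic equivalence} if the classes \eqref{mult} are algebraically trivial.
\end{defn}

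The first notion is due to Corti--Hanamura \cite{CH}. A multiplicative motivic decomposition is conjectured to exist for the Hitchin system in \cite[Remark 0.3(b) and Section 5.1]{MSY2}, and for all Lagrangian fibrations in the discussion after \cite[Conjecture 3.11]{MSY3}. It makes the Chow ring of $M$ bigraded. The statement modulo algebraic equivalence already implies that $Rf_*\BQ_M$ is a graded algebra in $D^{\mathrm b}_{\mathrm c}(B)$, so that the perverse filtrations on the cohomology of $M$ and of every fiber have multiplicative splittings.

\subsection{Rank two}

Let $\Sigma$ be a nonsingular projective curve of genus $g$.

\begin{thm}[Rank two]\label{thmA}
Assume $g\geq2$. The Hitchin system on the moduli space of stable Higgs bundles of rank $2$ and odd degree admits a multiplicative motivic decomposition over the whole Hitchin base. The same holds for its $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ versions.
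\end{thm}

\subsection{Arbitrary groups}

Let $G$ be $\mathrm{GL}_n$ or an almost simple group, with Cartan algebra $\Ft$. Let $D\subset\Sigma$ be a nonempty finite set with $2g-2+|D|>0$, and let $\xi\in\Ft^D$. A parabolic Higgs bundle with residue $\xi$ consists of a $G$-bundle $\CE$, a Borel reduction at each $p\in D$, and a section $\varphi\in H^0(\Sigma,\ad\CE\otimes\omega_\Sigma(D))$ whose residue at $p$ lies in the Borel subalgebra and maps to $\xi_p\in\Ft$. We fix generic parabolic weights and consider the Hitchin system of stable objects
\[
f_\xi:M_\xi\to B_\xi .
\]
For $\xi=0$ this is the strongly parabolic Hitchin system.

\begin{thm}[Parabolic Hitchin systems]\label{thmB}
For every residue $\xi$ the following hold over the whole base $B_\xi$.
\begin{enumerate}
\item[(a)] If $\omega_\Sigma$ is torsion in $\mathrm{Pic}(\Sigma\setminus D)$, then $f_\xi$ admits a multiplicative motivic decomposition.
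\item[(b)] In general, $f_\xi$ admits a motivic decomposition which is multiplicative modulo algebraic equivalence.
\end{enumerate}
\end{thm}

The hypothesis of (a) is automatic for $g\leq1$. On an arbitrary curve it holds as soon as $D$ contains the zeros and poles of a meromorphic pluricanonical form.

The same method applies without poles. We call a point of a Hitchin base \emph{elliptic} if the Higgs bundles above it are generically regular semisimple and have no reduction to a proper parabolic subgroup. For $\mathrm{GL}_n$ this means that the spectral curve is integral.

\begin{thm}[The elliptic locus]\label{thmC}
Assume $g\geq 2$. Every elliptic point of the base of the usual $G$-Hitchin system has a Zariski neighborhood over which the system admits a multiplicative motivic decomposition.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item[(a)] For $n\geq3$ we do not settle the conjecture for the usual $\mathrm{GL}_n$-Hitchin system over its whole base; see Section \ref{sec5}.
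\item[(b)] Theorem \ref{thmA} implies \cite[Conjecture 5.1]{MSY2} in rank two. It also implies \cite[Conjecture 5.2]{MSY2} in rank two for the filtration defined by our projectors. We do not compare these with the Fourier projectors of \cite{MSY2}.
\end{enumerate}
\end{rmk}

\subsection{Background and relations to other work}

\subsubsection{Filtrations and decompositions}
The perverse \emph{filtration} is multiplicative, motivically, for compactified Jacobians of integral locally planar curves \cite{MSY1,MSY2}. Further results on multiplicative filtrations appear in \cite{BFIM,La,WWY,Wen}.

Multiplicative \emph{decompositions} are rarer. The closest earlier result is the theorem of Maulik--Shen--Yin \cite[Theorem 0.7]{MSY4}, which provides one in $D^{\mathrm b}_{\mathrm c}(B)$ for Lagrangian compactified Jacobian fibrations of integral locally planar curves. Its proof uses Fourier--Mukai duality and an index theorem from deformation quantization, and its conclusion is cohomological. At the level of cycles, the motivic conjectures of \cite{BMSY} were verified there for elliptic $K3$ surfaces. Our theorems concern Chow groups, allow reducible and nonreduced fibers, and require no Fourier--Mukai transform.

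\subsubsection{Ideas taken from earlier work}
The eigenspaces of a derivation are also used in \cite{MSY4}. In cohomology, an $\mathfrak{sl}_2$-triple built from Hecke operators is central to \cite{HMMS}, and motivic $\mathfrak{sl}_2$-triples go back to K\"unnemann \cite{Ku}. Specialization from a general residue, and the correspondence given by the locus of zero residue, come from \cite{HMMS,MSY2}. The affine Weyl group action in Section \ref{sec4} is Yun's \cite{Yun}. The new step is the proof of the Leibniz rule on $M\times_BM\times_BM$.

\subsubsection{Idea of the proofs}
On a Jacobian, the grading operator is obtained by multiplying the Poincar\'e class at a point of the curve with the logarithm of the translation by that point, and integrating over the curve. The difficulty is that a singular point of a spectral curve defines no translation.

In rank two we add a pole at a moving point $x\in\Sigma$. For nonzero residue the translations at $x$ are automorphisms, and their logarithms are derivations. The Leibniz rule specializes to residue zero, and a computation on a $\BP^1$-bundle transfers it to the original moduli space.

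In general we replace translations by the lattice part of Yun's action. This action does not preserve the cup-product, so every alcove carries its own product. The jump of the product across a wall, the jump of that jump across a smaller face, and so on, are cycles supported over nilpotent cones. We show that each is annihilated by the roots normal to its face, up to terms which can be moved to $D$. The failure of the Leibniz rule is then the divergence of a periodic vector field with no sources on the walls, and it vanishes by the divergence theorem.

\section{Derivations and motivic decompositions}\label{sec1}

In this section we reduce the main theorems to the construction of a derivation.

\subsection{Motivic background}

We use Beilinson motives \cite{CD}, extended to stacks as in \cite{RS}. For $f:X\to B$ we write $h(X)=f_*\mathbf 1$. This is a commutative algebra, whose product we denote by $\mu$. We abbreviate $(k)[2k]$ to $\langle k\rangle$. If $M$ is nonsingular and proper over $B$, then
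\begin{equation}\label{hom}
\Hom\big(h(M)^{\otimes r},h(M)\langle k\rangle\big)=\Chow_{\dim M-k}(M\times_B\dots\times_BM)\qquad(r+1\text{ factors}),
\end{equation}
and composition is that of correspondences; see \cite{Jin}. Under \eqref{hom}, $\mu$ is the small diagonal. A Deligne--Mumford stack has the same motive and Chow groups as its coarse space.

A \emph{derivation} is a morphism $\sE$ with $\sE\mu=\mu(\sE\otimes1+1\otimes\sE)$. We sometimes write such an identity of correspondences with elements, as in $\sE(ab)=\sE(a)b+a\sE(b)$. A divisor class also denotes the operator of multiplication by it.

\begin{lem}\label{nil}
All motives below are constructible, and in \textup{(b)} and \textup{(c)} the base is an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(a)] An endomorphism of a motive over a variety is nilpotent if it is nilpotent at every geometric point.
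\item[(b)] The $\otimes$-nilpotent morphisms form an ideal, and the endomorphisms in this ideal are nilpotent. The ideal contains the difference of any two members of a family of morphisms parameterized by a connected nonsingular projective curve.
\item[(c)] If a connected commutative algebraic group $P$ acts on a variety $Y$, then its elements act unipotently on $h(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), let $\phi$ be such an endomorphism of $K$. By continuity, some $\phi^a$ vanishes on a dense open set, so it factors through $K\to i_*i^*K$, where $i$ is the inclusion of the complement. By induction some $\phi^b$ vanishes on $i^*K$, and then $\phi^{a+b}=0$.

The first sentence of (b) holds because constructible motives over such a field are dualizable \cite[Section 7.4]{AK}. The second is the theorem of Voevodsky and Voisin \cite{Voe,Voi} for $0$-cycles on a curve.

In (c), the action factors through the Pontryagin ring $\Hom(\mathbf 1,M(P))$, where $M(P)$ is the homological motive. By \cite{AEH}, $M(P)$ is a symmetric algebra with finitely many nonzero terms. Hence the augmentation ideal is nilpotent.
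\end{proof}

\subsection{A criterion}

Let $\sim$ denote either rational or algebraic equivalence, and let ${}^t(-)$ denote the transpose of a correspondence.

\begin{prop}\label{crit}
Let $f:M\to B$ be proper and flat of relative dimension $N$, with $M,B$ nonsingular, and let $\theta$ be a relatively ample $\BQ$-divisor class. Suppose that $\sE:h(M)\to h(M)$ and $\sF:h(M)\to h(M)\langle-1\rangle$ satisfy the following modulo $\sim$:
\begin{enumerate}
\item[(i)] $\sE$ is a derivation;
\item[(ii)] $\sE(\theta)=2\theta$;
\item[(iii)] $[\theta,\sF]-\sE$ equals its transpose.
\end{enumerate}
Then $f$ has a motivic decomposition which is multiplicative modulo $\sim$. If $M$ is connected, its projectors are polynomials in $\sE$.
\end{prop}

\begin{proof}
A derivation annihilates idempotents. Taking diagonal blocks of $\sE$ and $\sF$, we may therefore assume that $M$ is connected.

\emph{Step 1.} Push the identity (i) forward along the projection of $M\times_BM\times_BM$ that forgets the output factor. Since $\Chow^0(M)=\BQ$, we get $\sE+{}^t\sE\sim 2c$ for some $c\in\BQ$. Put $\sH=\sE-c$ and replace $\sF$ by $\frac12(\sF+{}^t\sF)$. As ${}^t[\theta,\sF]=-[\theta,{}^t\sF]$, the hypotheses give
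\begin{equation}\label{sl2}
[\theta,\sF]\sim\sH,\qquad[\sH,\theta]\sim2\theta .
\end{equation}

\emph{Step 2.} We show that $\sH$ is annihilated, modulo rational equivalence, by a polynomial whose roots are integers in $[-N,N]$. Work first at a geometric point of $B$ and modulo $\otimes$-nilpotent morphisms. Then \eqref{sl2} holds with equalities by Lemma \ref{nil}(b), and
\begin{equation}\label{morozov}
\theta^m\sF-\sF\theta^m=m\,\theta^{m-1}(\sH+m-1).
\end{equation}
Moreover $\theta^{N+1}=0$, since on the fiber a multiple of $\theta$ is pulled back from $\BP^N$.

Suppose that $\theta^mp_m(\sH)=0$, or equivalently $p_m(\sH-2m)\theta^m=0$. Multiplying \eqref{morozov} by $p_m(\sH-2m)$ on the left and by $p_m(\sH)$ on the right gives $\theta^{m-1}p_{m-1}(\sH)=0$, where
\[
p_{m-1}(z)=(z+m-1)\,p_m(z)\,p_m(z-2).
\]
Starting from $p_{N+1}=1$, we obtain polynomials $p_m$ with integer roots in $[-N,N-2m]$. By Lemma \ref{nil}(a) and (b), $p_0(\sH)$ is nilpotent on $h(M)$.

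Let $\Fr_k$ be the projector onto the generalized eigenspace of $\sH$ for the eigenvalue $k-N$.

\emph{Step 3.} Consider the graded endomorphism algebra of $\bigoplus_k{}^{\mathfrak p}\mathcal H^{k+\dim B}(Rf_*\BQ_M)$. By relative hard Lefschetz \cite{BBD}, it contains an $\mathfrak{sl}_2$-triple $(\theta,\sH_0,\sF_0)$, where $\sH_0$ acts by $k-N$ on the $k$-th summand. By \eqref{sl2},
\[
(\ad\theta)^2(\sF-\sF_0)=[\theta,\sH-\sH_0]=0.
\]
Since $(\ad\theta)^2$ is injective in degree $-2$, we have $\sF=\sF_0$ and $\sH=\sH_0$ in this algebra. Hence the $\Fr_k$ form a motivic decomposition.

The unit lies in the summand $k=0$ and is annihilated by $\sE$, so $c=N$. Thus $\sE-k$ is nilpotent on the image of $\Fr_k$. By (i), a power of $\sE-k-l$ annihilates $\mu(\Fr_k\otimes\Fr_l)$ modulo $\sim$. This proves \eqref{mult} modulo $\sim$.
\end{proof}

\subsection{Two reductions}

\begin{lem}\label{red}
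The existence of a motivic decomposition which is multiplicative modulo $\sim$ passes
\begin{enumerate}
\item[(a)] from the part of a family $M\to B\to\BA^1$ over a dense open subset of $\BA^1$ to every fiber, if $M\to B$ is proper and $M,B$ are smooth over $\BA^1$;
\item[(b)] from a Hitchin system for $\mathrm{PGL}_n$, parabolic or not, to the corresponding system for $\mathrm{GL}_n$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the specialized projectors form a motivic decomposition by \cite[Proposition 4.1 and Corollary 4.2]{MSY2}, whose proof applies to Deligne--Mumford stacks as well. Specialization commutes with composition and preserves $\sim$ and the small diagonal. Hence it preserves \eqref{mult}.

For (b), let $J$ be the Jacobian of $\Sigma$. It acts on the $\mathrm{GL}_n$-moduli space over the Hitchin base. By Lemma \ref{nil}, the finite subgroup $J[n]$ acts unipotently, hence trivially, on the relative motive. The quotient by $J[n]$ is the product of the $\mathrm{PGL}_n$-moduli space, a $J$-torsor, and the affine space of traces. We take the product of the given decomposition with that of $J$ \cite{DM}.
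\end{proof}

\section{Rank two: a moving pole}\label{sec2}

In this section we prove Theorem \ref{thmA}. Let $M\to B=H^0(\Sigma,\omega_\Sigma^{\otimes2})$ be the Hitchin system of stable trace-free Higgs bundles of rank $2$ with a fixed determinant of odd degree. Put $\kappa=c_1(\omega_\Sigma)$.

\subsection{Moduli spaces}

Let $\mathcal X$ be the moduli space of tuples $(x,\epsilon,\CE,\varphi,\ell)$, where $(x,\epsilon)\in\Sigma\times\BA^1$, the pair $(\CE,\varphi:\CE\to\CE\otimes\omega_\Sigma(x))$ is stable and trace-free with the given determinant, and $\ell\subset\CE_x$ is a line on which the residue acts by $\epsilon$. This space is smooth over $\Sigma\times\BA^1$; see \cite[Section 1.2 and Proposition 3.2]{MSY2}. The Hitchin map gives a proper morphism \cite{Ni}
\[
\mathcal X\to\mathcal W=\big\{(x,\epsilon,a)\mid a\in H^0(\Sigma,\omega_\Sigma(x)^{\otimes2}),\ a(x)=\epsilon^2\big\}.
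\]
Consider the divisor classes
\[
\alpha=c_1\big(\mathcal Hom(\ell,\CE_x/\ell)\big),\qquad\theta=-\tfrac14\int_\Sigma\ch_2(\mathcal End\,\CE).
\]
On $M$, the same formula for $\theta$ gives a positive multiple of the determinant class, which is relatively ample.

Let $\mathcal P\to\mathcal W_0$ be the fiber over $\epsilon=0$.

\begin{lem}\label{y}
The motive of $\mathcal P$ over $\mathcal W_0$ has a derivation $y$ with $y(\theta)=\alpha$ and $y(\alpha)=2\kappa$.
\end{lem}

\begin{proof}
By specialization, it suffices to construct $y$ over $\epsilon\neq0$. There the spectral curve has two nonsingular points $x_\pm$ above $x$, corresponding to the eigenvalues $\pm\epsilon$. It is integral, since otherwise $a$ would be the square of a $1$-form with exactly one simple pole.

Tensoring the spectral sheaf with $\mathcal O(x_+-x_-)$ therefore defines an automorphism $\tau$ over $\mathcal W$. A fixed power $\tau^m$ acts on every fiber through the identity component of the Prym variety. By Lemma \ref{nil}, $(\tau^m)^*$ is a unipotent algebra automorphism. Hence $y=\frac1m\log(\tau^m)^*$ is a derivation.

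The fibers of the spectral sheaf at $x_+$ and $x_-$ are $\ell$ and $\CE_x/\ell$, and $\tau$ twists them by $\omega_\Sigma^{-1}$ and $\omega_\Sigma$. Thus $\tau^*\alpha=\alpha+2\kappa$. In $K$-theory, $\tau$ changes $\CE$ by the pushforward of $\ell\otimes\omega_\Sigma^{-1}-\CE_x/\ell$ along the graph of $x$. This leaves $\ch_1(\CE)$ unchanged and changes $\int_\Sigma\ch_2(\CE)$ by $-\alpha-\kappa$. Since $\ch_2(\mathcal End\,\CE)=4\ch_2(\CE)-\ch_1(\CE)^2$, we get $\tau^*\theta=\theta+\alpha+\kappa$. The formulas follow by taking logarithms.
\end{proof}

\subsection{Correspondences}

The locus $\mathcal R\subset\mathcal P$ where the residue vanishes gives a diagram over $\mathcal W_0$:
\[
\begin{tikzcd}
\mathcal R\arrow[r,"j"]\arrow[d,"\rho"]&\mathcal P\\ M\times\Sigma.
\end{tikzcd}
\]
Here $\rho$ is a $\BP^1$-bundle with relative tangent class $\alpha$. The residue is a section of $\mathcal Hom(\CE_x/\ell,\ell)$ on $\mathcal P$, and it cuts out $\mathcal R$ as a divisor with normal class $-\alpha$. On $\mathcal R$ we have $\rho_*\alpha=2$ and $\alpha^2=\rho^*\ch_2(\mathcal End\,\CE)$.

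Set $u=j_*\rho^*$ and $v=\rho_*j^*$. The projection and self-intersection formulas give the following identities of relative correspondences, with $a,b$ in $h(M\times\Sigma)$ and $z$ in $h(\mathcal P)$:
\begin{equation}\label{uv}
vu=-2,\qquad u(a)\,u(b)=-\alpha\,u(ab),\qquad v\big(z\,u(b)\big)=-v(\alpha z)\,b .
\end{equation}

\subsection{Proof of Theorem \ref{thmA}}

Put $\sD=\frac12\,v\,\alpha\,y\,u$. This is a correspondence over $B\times\Sigma\subset\mathcal W_0$. Applying $y$ to the second identity of \eqref{uv}, we obtain
\[
yu(a)\cdot u(b)+u(a)\cdot yu(b)=-\alpha\,yu(ab)-2\kappa\,u(ab).
\]
Now apply $v$ and use the other two identities. The result is
\[
\sD(ab)=\sD(a)\,b+a\,\sD(b)+2\kappa\,ab .
\]
Hence $\sD+2\kappa$ is a derivation. Pushing forward along $\Sigma$, we get a derivation of $h(M)$ over $B$,
\[
\sE=\tfrac12\int_\Sigma(\sD+2\kappa).
\]

The class $\theta$ commutes with $u$ and $v$. By Lemma \ref{y} we have $[y,\theta]=\alpha$ and $[y^2,\theta]=2\alpha y+2\kappa$. The first relation gives
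\[
[\sD,\theta]=\tfrac12v\alpha^2u=-\ch_2(\mathcal End\,\CE),\qquad\text{so}\qquad[\sE,\theta]=2\theta .
\]
For $\sF=-\frac18\int_\Sigma vy^2u$, the second gives
\[
[\theta,\sF]=\tfrac18\int_\Sigma(4\sD-4\kappa)=\sE-(3g-3).
\]
Proposition \ref{crit} now proves the theorem for $\mathrm{SL}_2$. The construction commutes with the action of $J[2]$, so the decomposition descends to the $\mathrm{PGL}_2$-moduli space. Lemma \ref{red}(b) gives the case of $\mathrm{GL}_2$. \qed

\section{Cycles on the triple Steinberg variety}\label{sec3}

In this section we prove two results in classical Springer theory. They control the failure of the Springer action to preserve products.

\subsection{Springer theory}

Let $H$ be a semisimple group of adjoint type, possibly trivial, with Lie algebra $\Fh$ and nilpotent cone $\mathcal N$. Let $q:\widetilde\Fh\to\Fh$ be the Grothendieck--Springer map, and let $\BG_m$ act by scaling. We consider the algebra $\Spr=q_*\mathbf 1$ on the stack $\Fh/(H\times\BG_m)$. As in \eqref{hom},
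\[
\Bil^k(H):=\Hom(\Spr\otimes\Spr,\Spr\langle k\rangle)=\Chow^{H\times\BG_m}_{\dim H-k}(Z),\qquad Z=\widetilde\Fh\times_\Fh\widetilde\Fh\times_\Fh\widetilde\Fh .
\]

The Weyl group acts on $\Spr$ by the closures of the graphs of the deck transformations over the regular semisimple locus $\Fh^{\mathrm{rs}}$. Its invariant part is $\mathbf 1$. A weight $\zeta$ acts by the first Chern class of the associated line bundle on $\widetilde\Fh$. For a simple root $\alpha$ we have the graded Hecke relation
\begin{equation}\label{hecke}
s_\alpha\,\zeta\,s_\alpha=s_\alpha(\zeta)+\langle\zeta,\alpha^\vee\rangle\,\hbar\,s_\alpha ,
\end{equation}
where $\hbar$ is a generator of $\Chow^1(B\BG_m)$; see \cite{Lu,CG}, and \cite{ES} for the motivic version. The Weyl group acts on $\Bil^k(H)$ by
\begin{equation}\label{conj}
w\cdot m=w\circ m\circ(w^{-1}\otimes w^{-1}).
\end{equation}

We call $m\in\Bil^0(H)$ \emph{concentrated} if it vanishes over $\Fh\setminus\mathcal N$. For trivial $H$ every class is concentrated.

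\subsection{Crossing a wall}

Let $J$ be a set of simple roots, with parabolic subgroup $P_J$, Levi subgroup $L_J$, and adjoint quotient $H_J$ of $L_J$. Pulling back and pushing forward along
\[
\Fh_J/H_J\leftarrow\mathfrak p_J/P_J\to\Fh/H
\]
sends $\Spr$ to $\Spr$, and defines a map $\Ind_J:\Bil^0(H_J)\to\Bil^0(H)$. On cycles, it is the flat pullback to the locus in $Z$ where the three Borel subgroups lie in a common parabolic subgroup of type $J$. For example, $\Ind_\emptyset(1)=\mu$.

\begin{lem}\label{wall}
Let $J,J'$ each omit exactly one simple root. Let $w$ be an element of the Weyl group with $w(J)=J'$, and use it to identify $H_J$ with $H_{J'}$. If $m\in\Bil^0(H_J)$ is concentrated, then so is
\[
w\cdot\Ind_J(m)-\Ind_{J'}(m).
\]
\end{lem}

\begin{proof}
Let $\widetilde\Fh^J\subset\widetilde\Fh$ be the preimage of the open subset of the Cartan algebra on which no root outside $L_J$ vanishes. Then $\widetilde\Fh^J=H\times^{L_J}\widetilde{\mathfrak l}_J^{\,\circ}$, where $\widetilde{\mathfrak l}_J^{\,\circ}$ is the corresponding open subset of the Grothendieck--Springer space of $L_J$. Conjugation by $w$ gives an isomorphism $\widetilde\Fh^J\simeq\widetilde\Fh^{J'}$ over $\Fh$ which extends the deck transformation $w$. So over $\widetilde\Fh^J$ the Springer correspondence of $w$ is the graph of this isomorphism.

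Represent $m$ by a class over the nilpotent cone of $\Fh_J$. On the support of its pullback, the three points of $\widetilde\Fh$ map to the center of $\mathfrak l_J$ in the Cartan algebra. This center is a line, and a root outside $L_J$ vanishes on it only at the origin. Hence, over $\Fh\setminus\mathcal N$, the three points lie in $\widetilde\Fh^J$. The isomorphism above carries the pullback of $m$ for $J$ to its pullback for $J'$.
\end{proof}

\subsection{A vanishing theorem}

\begin{prop}\label{van}
Assume that $H$ is nontrivial. Let $m\in\Bil^0(H)$ be concentrated and let $\zeta$ be a weight. Then
\[
\zeta\circ m=\hbar\,m'\quad\text{for some }m'\in\Bil^0(H).
\]
If $H$ has rank at least $2$, we can take $m'$ to vanish over $\Fh^{\mathrm{rs}}$. If $H$ has rank $1$ with reflection $s$, then over $\Fh^{\mathrm{rs}}$ the class $m'$ is a linear combination of $\mu$, $s\mu$, $\mu(s\otimes1)$, and $\mu(1\otimes s)$.
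\end{prop}

\begin{proof}
Let $Z^{\mathrm{nil}}\subset Z$ be the preimage of $\mathcal N$. Let $Z'=Z$ in rank $1$, and let $Z'$ be the preimage of $\Fh\setminus\Fh^{\mathrm{rs}}$ otherwise. We claim that
\begin{equation}\label{zero}
\Chow^H_k(Z^{\mathrm{nil}})\to\Chow^H_k(Z')\quad\text{is zero for }k<\dim H.
\end{equation}
Granting this, $\zeta\circ m$ comes from an $(H\times\BG_m)$-equivariant class on $Z'$ which vanishes when $\BG_m$ is forgotten. Such a class is divisible by $\hbar$ on $Z'$. In rank $1$, the four forms listed are the components of $Z$ over $\Fh^{\mathrm{rs}}$. So it remains to prove \eqref{zero}.

Fix a Borel subgroup $\mathbf B$ with Lie algebra $\mathfrak b$ and nilradical $\mathfrak n$, and let $\mathrm{Fl}$ be the flag variety. Then $Z=H\times^{\mathbf B}Y$, where
\[
Y=\{(X,\mathfrak b_2,\mathfrak b_3)\mid X\in\mathfrak b\cap\mathfrak b_2\cap\mathfrak b_3\}\longrightarrow\mathrm{Fl}^2 .
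\]
The fibers are the Lie algebras of the stabilizers in $\mathbf B$. Define $Y^{\mathrm{nil}}$ and $Y'$ accordingly. We show, by Noetherian induction on closed $\mathbf B$-stable subsets $S\subset\mathrm{Fl}^2$, that every class $z\in\Chow^{\mathbf B}_k(Y^{\mathrm{nil}}|_S)$ with $k<\dim\mathbf B$ vanishes on $Y'$. We may assume that $S$ is irreducible.

Over a small enough dense stable open subset $O\subset S$, the fibers of $Y$ form a vector bundle. Their images in $\mathfrak b/\mathfrak n$ are Lie algebras of subtori. There are only countably many of these, so we may assume that the image is a constant subspace $\Ft_O$. Then $Y^{\mathrm{nil}}|_O$ is the kernel subbundle. Let $V$ be its closure.

The group $\Chow_*^{\mathbf B}(O)$ is generated by stable subvarieties over the polynomial ring in the characters \cite{Br}. After shrinking $O$, the class $z$ therefore agrees over $O$ with $p\cdot[V]$ for a homogeneous polynomial $p$ in the characters. By induction we may assume $z=p\cdot[V]$.

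Suppose that $\Ft_O=0$. Then $\dim V$ is the sum of $\dim O$ and the dimension of a stabilizer, so $\dim V\geq\dim\mathbf B$ and $\deg p>0$. The stabilizers have unipotent identity components. By Rosenlicht's theorem, every character then has a nonzero multiple which is the weight of a rational semi-invariant on $O$. Hence $z$ vanishes over a smaller open set, and the induction applies.

Suppose that $\Ft_O\neq0$, and choose $0\neq\gamma\in\Ft_O$. In rank at least $2$ we can choose $\gamma$ on a root hyperplane. This is clear if $\dim\Ft_O\geq2$. If $\Ft_O$ contains a regular element, then the three Borel subalgebras contain a common regular semisimple element, hence a common Cartan subalgebra, and again $\dim\Ft_O\geq2$.

Let $V_\gamma\subset Y'$ be the closure of the subbundle of $Y|_O$ on which $X\equiv\epsilon\gamma$ modulo $\mathfrak n$ for some scalar $\epsilon$. Then $\epsilon$ is an invariant function on $V_\gamma$. Its divisor is $V$ plus components contained in $Y^{\mathrm{nil}}|_{S\setminus O}$. So on $Y'$ the class $z$ equals a class coming from $Y^{\mathrm{nil}}|_{S\setminus O}$, and the induction applies again.
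\end{proof}

\section{Global Springer theory and the Leibniz rule}\label{sec4}

\subsection{Setup}

Let $G$ be almost simple. Let $L$ be a line bundle on $\Sigma$, either equal to $\omega_\Sigma$ with $g\geq2$, or of positive degree greater than $2g-2$. Let $B$ be a nonsingular variety with a morphism to the elliptic locus of the $L$-twisted Hitchin base, and let $f:M\to B$ be the pullback of the Hitchin fibration.

We use the following facts from \cite{Fa,Ngo}, where the elliptic locus is called anisotropic.
\begin{itemize}
\item The stack $M$ is Deligne--Mumford, and it is proper and flat over $B$.
\item The determinant class $\theta=-\int_\Sigma\ch_2(\ad\CE)$ is relatively ample.
\item A commutative group stack $P$ of finite type over $B$ acts on $M$.
\end{itemize}

\begin{thm}\label{core}
Assume that $M$ is nonsingular, and that all Higgs fields in $M$ are regular semisimple along a fixed nonempty finite set $D\subset\Sigma$. Then $f$ has a motivic decomposition which is multiplicative modulo algebraic equivalence. If $L$ and $\omega_\Sigma$ are torsion on $\Sigma\setminus D$, then $f$ has a multiplicative motivic decomposition.
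\end{thm}

Let $\sim$ be the equivalence relation in the conclusion, and put $K=h(M)$. Until the end of the proof, morphisms $K^{\otimes r}\to K\langle k\rangle$ are taken modulo $\sim$. In both cases, $c_1(L)$ and $c_1(\omega_\Sigma)$ are equivalent to $\BQ$-divisors supported on $D$.

We write $K_\Sigma$ for the pullback of $K$ to $B\times\Sigma$, and $\int_\Sigma$ for the pushforward of correspondences from $B\times\Sigma$ to $B$.

\subsection{The affine Weyl group action}

Let $W$ be the Weyl group, $\Lambda$ the coroot lattice, and $\widetilde W=\Lambda\rtimes W$. We write $t_\lambda$ for translations and $s_0,\dots,s_r$ for the simple reflections. The faces $F_J$ of the fundamental alcove $F_\emptyset\subset\Lambda_\BR$ are indexed by the proper subsets $J\subset\{0,\dots,r\}$.

Let $X$ classify a point of $M$, a point $x\in\Sigma$, and a Borel reduction at $x$ compatible with the Higgs field. Let $A$ be the motive of $X$ over $B\times\Sigma$. We do not need $X$ to be nonsingular. We recall three geometric facts from \cite{Yun}.

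\begin{enumerate}
\item[(Y1)] Let $H_J$ be the adjoint quotient of the Levi factor of the parahoric subgroup of type $J$. There are parahoric Hitchin stacks $M_J$ over $B\times\Sigma$ and Cartesian squares, compatible with inclusions of subsets,
\[
\begin{tikzcd}
X\arrow[r]\arrow[d]&\widetilde\Fh_J/(H_J\times\BG_m)\arrow[d,"q"]\\
M_J\arrow[r,"\ev_J"]&\Fh_J/(H_J\times\BG_m).
\end{tikzcd}
\]
The class $\hbar$ pulls back to $\pm c_1(L)$, and $M_{\{1,\dots,r\}}=M\times\Sigma$.

\item[(Y2)] The space of affine weights $\BQ\theta\oplus\Lambda_\BQ^*\oplus\BQ\delta$ maps to divisor classes on $X$. Here $\zeta\in\Lambda_\BQ^*$ is sent to the Chern class given by the Borel reduction, and $\delta$ to $\pm c_1(\omega_\Sigma)$. The simple affine roots in $J$ are pulled back from the roots of $H_J$, and a weight fixed by $s_i$ is pulled back from $M_{\{i\}}$. Translations act on affine weights by
\[
t_\lambda(\zeta)=\zeta-\langle\zeta,\lambda\rangle\delta,\qquad t_\lambda(\theta)=\theta+\lambda^*-\tfrac12(\lambda,\lambda)\delta,
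\]
where $(\,,)$ is a nonzero multiple of the Killing form and $\lambda^*=(\lambda,-)$.

\item[(Y3)] Over $B\times D$ the maps $X\to M_J$ are \'etale. Their deck transformations generate an action of $\widetilde W$ on $X|_{B\times D}$. A geometric fiber is a union of $|W|$ copies of $M_b$, and $t_\lambda$ acts on each copy through $P_b$.
\end{enumerate}

By (Y1) and proper base change, the Springer actions of the groups $H_J$ induce compatible actions on $A$. Every Coxeter relation involves a proper subset $J$, so we obtain an action of $\widetilde W$ on $A$ which fixes the unit. This is Yun's action, carried out for motives. The $W$-invariant part of $A$ is $K_\Sigma$. We denote the inclusion and the averaging projection by
\[
\iota:K_\Sigma\to A,\qquad\pi:A\to K_\Sigma .
\]
The map $\iota$ is a morphism of algebras, and $\pi$ is $K_\Sigma$-linear.

By (Y2), the relation \eqref{hecke} holds for all affine weights and all $s_i$. Iterating it along a reduced word gives
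\begin{equation}\label{hecke2}
w\,\zeta\,w^{-1}=w(\zeta)-\hbar\sum_\beta\langle w(\zeta),\beta^\vee\rangle\,s_\beta .
\end{equation}
The sum runs over the positive affine roots whose walls separate $F_\emptyset$ and $wF_\emptyset$.

\subsection{Logarithms of translations}

Put $T_\lambda=\pi t_\lambda\iota\in\End(K_\Sigma)$. It depends only on the $W$-orbit of $\lambda$. Let
\[
\CT\subset\End(K)
\]
be the span of the restrictions $T_{j\alpha^\vee}|_p$, for $j\in\BZ$, $\alpha$ a root, and $p\in D$. It contains the identity. By (Y3), the transpose of $T_\lambda|_p$ is $T_{-\lambda}|_p$. Since $\alpha^\vee$ and $-\alpha^\vee$ are conjugate, every element of $\CT$ equals its transpose.

\begin{lem}\label{poly}
There is a sublattice $\Lambda_0=n_0\Lambda$ with $n_0\geq 1$ such that the following hold.
\begin{enumerate}
\item[(a)] The functions $\lambda\mapsto t_\lambda\iota$ and $\lambda\mapsto\pi t_\lambda$ are polynomial on $\Lambda_0$.
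\item[(b)] For every affine weight $\zeta$, the function
\[
R_\zeta(\lambda)=\int_\Sigma\pi\big(t_\lambda\circ\zeta-t_\lambda(\zeta)\circ t_\lambda\big)\iota
\]
is polynomial on $\Lambda_0$. At $\lambda=0$, its first derivatives and its Laplacian for $(\,,)$ lie in $\CT$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $n_0$ annihilating all the groups $\pi_0(P_b)$. Let $\sigma\in\BQ[\Lambda_0]^W$ have augmentation zero. It is central in $\BQ[\widetilde W]$, so it acts on $K_\Sigma$. At a geometric point $(b,p)$ with $p\in D$ it is nilpotent, by (Y3) and Lemma \ref{nil}(c). Its values at $(b,x)$ and $(b,p)$ differ by a $\otimes$-nilpotent morphism. By Lemma \ref{nil}(a) and (b), $\sigma$ is nilpotent on $K_\Sigma$.

These elements $\sigma$ generate an ideal of $\BQ[\Lambda_0]$ whose radical is the augmentation ideal $I$. Hence $I^a\iota=0$ and $\pi I^a=0$ for large $a$, which is (a).

The reflection in the wall $\alpha=j$ is $s_\alpha t_{-j\alpha^\vee}$, and $\pi s_\alpha=\pi$. So \eqref{hecke2} gives
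\[
R_\zeta(\lambda)=\sum_{\alpha>0}G_\alpha(\langle\alpha,\lambda\rangle,\lambda),\qquad
G_\alpha(k,\lambda)=\sum_{j=1}^kc_\alpha(j,k)\int_\Sigma\hbar\,T_{\lambda-j\alpha^\vee}.
\]
Here $c_\alpha$ is an affine linear function, and $\sum_{j=1}^k$ means $-\sum_{j=k+1}^0$ for $k<0$. By (a), $G_\alpha$ is polynomial on $n_0\BZ\times\Lambda_0$. Also $G_\alpha(0,\lambda)=0$.

It follows that the first derivatives and the Laplacian of $G_\alpha(\langle\alpha,\lambda\rangle,\lambda)$ at $0$ are combinations of $\partial_kG_\alpha$, $\partial_k^2G_\alpha$, and $\partial_k\partial_{\alpha^\vee}G_\alpha$ at $(0,0)$. These are combinations of values of $G_\alpha$ with $\lambda\in\BZ\alpha^\vee$. Such values lie in $\CT$, because $\hbar$ is equivalent to a divisor supported on $D$.
\end{proof}

Choose a basis of $\Lambda_\BQ$, with dual basis $\zeta_i$ and partial derivatives $\partial_i$. Let $\nabla^2$ be the Laplacian. We define
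\begin{equation}\label{EF}
\sE_0=\sum_i\partial_i\Big|_{\lambda=0}\int_\Sigma\pi\,\zeta_i\,t_\lambda\,\iota,\qquad
\sF_0=\nabla^2\Big|_{\lambda=0}\int_\Sigma T_\lambda .
\end{equation}
We will show that $\sE_0$ becomes a derivation after adding an element of $\CT$.

\subsection{Products attached to faces}

Let $\Bil^k=\Hom(A\otimes A,A\langle k\rangle)$, with the action \eqref{conj} of $\widetilde W$. Let $Q$ be the quotient of $\Hom(K\otimes K,K)$ by the span of
\[
T\mu,\qquad\mu(T\otimes1),\qquad\mu(1\otimes T),\qquad T\in\CT .
\]
For $m\in\Bil^1$ put
\[
[m]=\int_\Sigma\pi\,m\,(\iota\otimes\iota)\in Q.
\]
We call $m$ \emph{negligible} if $[w\cdot m]=0$ for all $w\in\widetilde W$. Let $U\subset\Bil^0$ consist of the forms which restrict over $B\times D$ to a rational multiple of $\mu$. By (Y3), $\mu$ is $\widetilde W$-invariant over $B\times D$, so $U$ is $\widetilde W$-stable.

\begin{lem}\label{negl}
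\begin{enumerate}
\item[(a)] Suppose that $m'\in\Bil^0$ restricts over $B\times D$ to a linear combination of forms $s\mu$, $\mu(s\otimes1)$, and $\mu(1\otimes s)$, where each $s\in\widetilde W$ is a reflection or the identity. Then $\hbar m'$ and $\delta m'$ are negligible.
\item[(b)] Let $m\in U$ and $\zeta\in\Lambda^*_\BQ$, and let $w\in\widetilde W$ have linear part $\overline w$. Then
\[
[\overline w(\zeta)\circ(w\cdot m)]=[w\cdot(\zeta\circ m)].
\]
\end{enumerate}
\end{lem}

\begin{proof}
The hypothesis of (a) is preserved by $\widetilde W$, so it suffices to show $[\hbar m']=[\delta m']=0$. These classes are combinations of the restrictions of $\pi m'(\iota\otimes\iota)$ to points $p\in D$. For the three kinds of forms, such a restriction is $T\mu$, $\mu(T\otimes1)$, or $\mu(1\otimes T)$, with $T=\pi s\iota|_p\in\CT$. Part (b) follows from (a) and \eqref{hecke2}.
\end{proof}

By (Y1), a class $m\in\Bil^0(H_J)$ induces a form $\ev_J^*m\in\Bil^0$. For $J\subset J_0$, proper base change gives $\ev_{J_0}^*\Ind_J(m)=\ev_J^*m$.

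\begin{defn}
A form is \emph{attached to the face} $F=wF_J$ if it equals $w\cdot\ev_J^*m$ for a concentrated class $m\in\Bil^0(H_J)$ and some $w$ with $F=wF_J$.
\end{defn}

Thus $\mu$ is attached to the fundamental alcove. For $J\neq\emptyset$ these forms vanish over $B\times D$, where $\ev_J$ takes values in the regular semisimple locus. So all of them lie in $U$. We write $\vec F$ for the direction of a face or of an affine subspace $F$.

\begin{prop}\label{faces}
Let $m$ be attached to a face $F$ with affine span $\Pi$.
\begin{enumerate}
\item[(a)] If $\zeta\in\Lambda^*_\BQ$ vanishes on $\vec F$, then $[\zeta\circ m]=0$.
\item[(b)] There are forms $m_{F'}$, attached to the faces $F'$ which are open in $\Pi$, such that
\begin{itemize}
\item $m_F=m$;
\item $m_{F'+\lambda}=t_\lambda\cdot m_{F'}$ for $\lambda\in\Lambda\cap\vec\Pi$;
\item if $F'$ and $F''$ share a face $F_0$ of codimension one, then $m_{F''}-m_{F'}$ is attached to $F_0$.
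\end{itemize}
\end{enumerate}
\end{prop}

\begin{proof}
Write $m=w\cdot\ev_J^*m_0$. Let $\alpha$ be the linear part of a simple affine root in $J$. It differs from that root by a multiple of $\delta$. By Proposition \ref{van} and Lemma \ref{negl}(a), the form $\alpha\circ\ev_J^*m_0$ is negligible. By Lemma \ref{negl}(b), $[\overline w(\alpha)\circ m]=0$. The weights $\overline w(\alpha)$ span the annihilator of $\vec F$, which proves (a).

For (b), the set $\Psi=w(J)$ is a base of the system of affine roots vanishing on $\Pi$. For every face $F'$ open in $\Pi$, there is a unique alcove $w'F_\emptyset$ whose closure contains $F'$ and on which $\Psi$ is positive. Then $F'=w'F_{J'}$ and $w'(J')=\Psi$ for some $J'$. The resulting bijection $J\simeq J'$ identifies $H_J$ with $H_{J'}$, up to an inner automorphism. Put
\[
m_{F'}=w'\cdot\ev_{J'}^*m_0 .
\]
The first property is clear. The second holds because $t_\lambda$ fixes $\Psi$, so that the element associated with $F'+\lambda$ is $t_\lambda w'$.

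For the third, write $F_0=w'F_{J_0}$. The element $w_1=(w')^{-1}w''$ lies in the Weyl group of $H_{J_0}$. The subsets $J',J''$ each omit one element of $J_0$, and $w_1(J'')=J'$. We have
\[
m_{F''}-m_{F'}=w'\cdot\ev_{J_0}^*\big(w_1\cdot\Ind_{J''}(m_0)-\Ind_{J'}(m_0)\big),
\]
and Lemma \ref{wall} applies.
\end{proof}

\subsection{The divergence theorem}

For $m\in U$ define a function $v_m:\Lambda_0\to\Lambda\otimes Q$ by
\begin{equation}\label{field}
\langle\zeta,v_m(\lambda)\rangle=[\zeta\circ(t_\lambda\cdot m)]=\int_\Sigma\pi\,t_\lambda\,\zeta\,m\,(t_{-\lambda}\iota\otimes t_{-\lambda}\iota),\qquad\zeta\in\Lambda_\BQ^* .
\end{equation}
The second equality holds in $Q$ by Lemma \ref{negl}(b). By Lemma \ref{poly}(a), $v_m$ is polynomial. We extend it to $\Lambda_\BR$ and view it as a vector field with coefficients in $Q_\BR$. Set
\[
\dv(m)=(\dv v_m)(0)\in Q .
\]
This is linear in $m$. For $\lambda\in\Lambda_0$ we have $v_{t_\lambda\cdot m}(z)=v_m(z+\lambda)$.

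\begin{prop}\label{gauss}
If $m$ is attached to a face, then $\dv(m)=0$. In particular $\dv(\mu)=0$.
\end{prop}

\begin{proof}
Let $m$ be attached to $F$, with affine span $\Pi$. Each $t_\lambda\cdot m$ is attached to a parallel face. By Proposition \ref{faces}(a), the field $v_m$ is therefore everywhere parallel to $F$. We argue by induction on $\dim F$. If $F$ is a point, then $v_m=0$.

Otherwise, take the forms $m_{F'}$ of Proposition \ref{faces}(b). By induction, adjacent forms have the same divergence. Hence $\dv(m_{F'})=\dv(m)$ for all $F'$. Let $\Lambda_\Pi=\Lambda_0\cap\vec\Pi$, a lattice of full rank in $\vec\Pi$. For $\lambda\in\Lambda_\Pi$ we get
\[
(\dv v_{m_{F'}})(\lambda)=\dv(m_{F'+\lambda})=\dv(m).
\]
Since the left side is polynomial, the same holds for all $\lambda\in\vec\Pi$.

Fix $z_0\in\Pi$ and define a piecewise polynomial vector field tangent to $\Pi$ by
\[
V(z)=v_{m_{F'}}(z_0-z),\qquad z\in F' .
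\]
It is $\Lambda_\Pi$-periodic, and its divergence on every $F'$ is $-\dv(m)$. Across a face $F_0$ of codimension one it jumps by the field of a form attached to $F_0$, and that field is parallel to $F_0$. Thus the normal component of $V$ is continuous.

Compose with an arbitrary linear functional on $Q$, and apply the divergence theorem on the compact torus $\Pi/\Lambda_\Pi$. The boundary terms cancel, so $\dv(m)=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{core}, \ref{thmB}, and \ref{thmC}}

\subsubsection{Proof of Theorem \ref{core}}
We check the three hypotheses of Proposition \ref{crit}.

\emph{The Leibniz rule.} Differentiate the last expression of \eqref{field} for $m=\mu$. Since $\iota$ is multiplicative and $\pi$ is $K_\Sigma$-linear, we get
\[
\dv(\mu)=\Big(\sum_i\partial_i\Big|_{\lambda=0}\int_\Sigma\pi\,t_\lambda\,\zeta_i\,\iota\Big)\mu-\mu(\sE_0\otimes1)-\mu(1\otimes\sE_0).
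\]
By Lemma \ref{poly}(b), the operator in parentheses differs from $\sE_0$ by an element of $\CT$. Proposition \ref{gauss} therefore gives
\[
\sE_0(ab)-\sE_0(a)\,b-a\,\sE_0(b)=T'(ab)+T(a)\,b+a\,T''(b)
\]
for some $T,T',T''\in\CT$. Symmetrizing in $a$ and $b$, we may assume $T''=T$. We have $\sE_0(1)=0$ and $T(1)=c$ for some $c\in\BQ$. Taking $a=1$ gives $T'=-T-c$. Consequently
\[
\sE=\sE_0+T-c
\]
is a derivation.

\emph{The class $\theta$.} Apply \eqref{hecke2} to the unit. We find that $t_\lambda$ sends the divisor class $\theta$ on $X$ to $\theta+\lambda^*$ plus a class from $\Sigma$. We also find that $\pi$ sends every $\zeta\in\Lambda^*_\BQ$ to a class from $\Sigma$. It follows that $T(\theta)=c\,\theta$. As the product of two divisor classes on $\Sigma$ is zero, we get
\[
\sE(\theta)=\sE_0(\theta)=\int_\Sigma\pi(\Omega),
\]
where $\Omega\in\mathrm{Sym}^2\Lambda^*_\BQ$ is the quadratic form $(\,,)$. On $X$, the class $\Omega$ is a nonzero multiple of $\ch_2(\ad\CE)$. Hence $\sE(\theta)=c'\theta$ with $c'\in\BQ^\times$.

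\emph{The commutator.} By (Y2) and the definition of $R_\theta$,
\[
\Big[\int_\Sigma T_\lambda,\ \theta\Big]=\int_\Sigma\pi\,\lambda^*\,t_\lambda\,\iota-\tfrac12(\lambda,\lambda)\int_\Sigma\delta\,T_\lambda+R_\theta(\lambda).
\]
Take the Laplacian at $\lambda=0$. By \eqref{EF} and Lemma \ref{poly}(b), we obtain $[\sF_0,\theta]\in2\sE+\CT$.

Elements of $\CT$ equal their transposes. So Proposition \ref{crit} applies to $2\sE/c'$ and $-\sF_0/c'$. \qed

\subsubsection{Proof of Theorem \ref{thmB}}
By Lemma \ref{red}(b), we may assume that $G$ is almost simple. Put $L=\omega_\Sigma(D)$.

As $\xi$ varies, the bases $B_\xi$ form an affine bundle over $\Ft^D$, because $H^1(\Sigma,L^{\otimes d}(-D))=0$ for $d\geq2$. The stacks $M_\xi$ form a smooth family, because the obstruction space is dual to the space of infinitesimal automorphisms, which vanishes by stability. For generic weights, the Hitchin map of this family is proper \cite{Fa,Yo}.

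Call $\xi$ general if every $\xi_p$ is regular and $\sum_p\langle\varpi,w_p\xi_p\rangle\neq0$ for all fundamental weights $\varpi$ and all $w_p\in W$. This removes finitely many hyperplanes from $\Ft^D$. A reduction of a Higgs bundle to a maximal parabolic subgroup produces a $1$-form with residues $\langle\varpi,w_p\xi_p\rangle$ for some $\varpi$ and $w_p$. By the residue theorem, all points of $B_\xi$ are thus elliptic for general $\xi$. Moreover, stability is then automatic, and the Borel reductions are determined by the residues. So $f_\xi$ is the restriction of the $L$-twisted Hitchin fibration to $B_\xi$.

Given any $\xi$, choose a line in $\Ft^D$ through $\xi$ and a general residue. Theorem \ref{core} applies to the total family over the general points of this line. If $\omega_\Sigma$ is torsion on $\Sigma\setminus D$, then so is $L$. Both parts of the theorem now follow from Lemma \ref{red}(a). \qed

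\subsubsection{Proof of Theorem \ref{thmC}}
Again we may assume that $G$ is almost simple. The Higgs fields above an elliptic point $b$ are regular semisimple outside a finite subset of $\Sigma$. Choose a meromorphic $1$-form whose divisor avoids this subset, and let $D$ be the support of that divisor. The elliptic points which are regular semisimple along $D$ form an open neighborhood of $b$. Theorem \ref{core} applies to it with $L=\omega_\Sigma$. \qed

\section{Questions}\label{sec5}

\subsection{Higher rank}
The computation of Section \ref{sec2} uses that the locus of zero residue is a divisor, which is special to rank two. The argument of Section \ref{sec4} uses that Hecke modifications preserve stability, which fails outside the elliptic locus.

\begin{question}
For $n\geq3$, can the Leibniz rule be transferred from the strongly parabolic $\mathrm{GL}_n$-Hitchin system to the usual one?
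\end{question}

\subsection{The canonical class}
The torsion hypothesis of Theorem \ref{thmB}(a) is used only to move $\hbar$ and $\delta$ to $D$. For a general pair $(\Sigma,D)$, the error term in our proof is the image of the degree zero class $c_1(\omega_\Sigma)-(2g-2)[p]$, with $p\in D$, under a correspondence from $\Sigma$ to the relative triple product.

\begin{question}
Can this term be removed, so that Theorem \ref{thmB}(a) holds for every pair $(\Sigma,D)$?
\end{question}

\end{document}
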